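# Explicit Codes that Achieve the List-Decoding Capacity for Erasures over Every Fixed Field

Claude

*Autonomous unpublished manuscript*

**Abstract**

The $r$-wise Hamming distance of a code determines how many worst-case erasures it can withstand when the decoder may output fewer than $r$ codewords. For large $r$, random codes of rate $R$ have a relative $r$-wise distance close to $1-R$, which is optimal. Achieving this with explicit binary codes is a long-standing open problem.

This paper solves the problem. For every finite field, every $0<\delta<1$ and every $\eta>0$, linear codes of rate at least $1-\delta-\eta$ are constructed in deterministic polynomial time that can be list-decoded from any fraction $\delta$ of erasures. The list size does not depend on the blocklength. Equivalently, all but a bounded number of their generalized Hamming weights are within $\eta n$ of the Singleton bound.

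The codes are subcodes of algebraic-geometry codes written out over the small field. The proof rests on two results. The first is a convexity argument that bounds the dimension of a space of functions whose values are only partly known. The second shows that certain Drinfeld modular curves with $N$ rational points over $\mathbb F_Q$ carry $\Omega(N)$ linearly independent functions of degree at most $N/Q^{1-\epsilon}$, far below their genus.

# 1 Introduction

The ideal erasure code is a maximum distance separable (MDS) code, for which any $Rn$ of the $n$ symbols determine the message. Over a fixed alphabet, long codes of a fixed rate $0<R<1$ cannot come close to this ideal, because of the Plotkin bound. The obstruction disappears if one looks at $r$ codewords at a time instead of two.

Lin, Moser, and Chen [1] study the *$r$-wise Hamming distance*, the number of positions in which $r$ codewords are not all equal. They show that these distances determine the error probability on the binary erasure channel (BEC), and they propose large minimum $r$-wise distances as a design criterion. Their fair weak flip codes are optimal in this respect, but the blocklength is exponential in the number of codewords. Their other designs for larger codes mostly come from random search.

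In this paper we address the design problem at positive rate. There the relative $r$-wise distance is at most $1-R+o(1)$, and random codes approach $1-R$ as $r$ grows. This is the list-decoding capacity for erasures. The task of reaching it explicitly over a small alphabet goes back to Guruswami [3] and Guruswami and Indyk [4], and it is posed again in [5]–[7]. We show that it can be reached by linear codes, at every rate, over every fixed finite field, and with constant list size (Theorem 11). To our knowledge, these are the first polynomial-time constructible codes that achieve this capacity over a fixed alphabet, even if polynomial lists are allowed.

The argument runs as follows. Take an algebraic-geometry code over a large field $\mathbb F_Q$ and write its symbols over $\mathbb F_q$. The codewords that vanish on the unerased positions form a space $V$ of functions. This space is only $\mathbb F_q$-linear and its functions need not have any zeros, so counting zeros does not bound it. We *enlarge* $V$ by multiplying it with all functions of very small degree. The enlarged space still obeys local constraints, twisted by the Frobenius map, and these force its dimension to be a small fraction of the length. On the other hand, we pass to a subcode in which every $V$ of large constant dimension is enlarged beyond that fraction.

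For this to work, the functions of very small degree must already span a space of dimension proportional to the length. The Riemann–Roch theorem cannot provide them. We find them on Galois versions of the curves of Bassa, Beelen, Garcia, and Stichtenoth [8], by restriction from a variety of higher dimension.

Section 2 fixes the setup and Section 3 reviews earlier work. Section 4 develops the tools, and Section 5 constructs and analyzes the codes. We conclude in Section 6. The proof of the theorem on curves is given in the appendix.

Throughout, $q$ is a fixed prime power; the main case is $q=2$. We write $[n]\triangleq\{1,\dots,n\}$. Powers of vectors are taken componentwise.

# 2 Setup and Definitions

## 2.1 The $r$-Wise Hamming Distance and Erasures

**Definition 1** ([1])**.** The *minimum $r$-wise Hamming distance* $d_{\min;r}(\mathscr C)$ of a code $\mathscr C\subseteq\mathbb F_q^n$ is the minimum, over all sets of $r$ distinct codewords, of the number of positions in which they are not all equal.

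**Definition 2.** A code is *$(\delta,L)$-erasure list-decodable* if every word with at most $\delta n$ erased positions is consistent with at most $L$ codewords.

This is the same as $d_{\min;L+1}>\delta n$. A linear code is $(\delta,q^s)$-erasure list-decodable exactly when the codewords supported in any set of at most $\delta n$ positions form a space of dimension at most $s$. In Wei's terminology [2], its $(s+1)$st generalized Hamming weight exceeds $\delta n$. The list is found by solving a linear system.

## 2.2 Function Fields

We follow [9]. Let $F/\mathbb F_Q$ be a function field of genus $g$. The Riemann–Roch space of a divisor $G$ is denoted by $\mathcal L(G)$. Its dimension is at least $\deg G+1-g$, and at most $\deg G+1$ if $\deg G\ge0$. A function in $\mathcal L(G)$ is determined by its values at any set of more than $\deg G$ rational places outside the support of $G$.

For fixed $Q$, places and Riemann–Roch spaces can be computed from a plane model of $F$ in polynomial time [10]. The computation is deterministic, because factoring polynomials over a fixed finite field is.

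# 3 Previous Results

## 3.1 The Capacity

By the pigeonhole principle, among $\mathsf M\ge r$ codewords there are $r$ that agree on the first $\lfloor\log_q(\mathsf M/r)\rfloor$ positions. This gives the following well-known bound.

**Lemma 3 (Singleton Bound).** *Every code with $\mathsf M\ge r$ codewords, linear or not, satisfies*
$$d_{\min;r}\le n-\lfloor\log_q(\mathsf M/r)\rfloor .$$

Hence codes that are $(\delta,L)$-erasure list-decodable with subexponential $L$ have rate at most $1-\delta+o(1)$. Random linear codes of rate $1-\delta-\eta$ have list size $q^{O(1/\eta)}$ [3], [6].

## 3.2 Explicit Constructions

For binary codes and $\delta=1-\tau$, Guruswami [3] obtains rate $\Omega(\tau^2/\log(1/\tau))$, against a capacity of $\tau$. Ben-Aroya, Doron, and Ta-Shma [7] construct nonlinear codes of rate $\tau^{1+\gamma}$ with very short lists, for any fixed $\gamma>0$ and small $\tau$.

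Ding, Jin, and Xing [6] show that algebraic-geometry codes over square fields come within $1/(\sqrt q-1)-1/q$ of capacity. They ask for explicit codes with constant or polynomial lists that narrow this gap.

For errors, explicit capacity-achieving codes are known if the alphabet may grow as the gap to capacity shrinks; see the survey [11]. Reed–Solomon codes over large prime fields have recently joined this list [12]. Over such alphabets the erasure problem is already solved by codes that are nearly MDS.

# 4 Algebraic-Geometry Codes with Partly Erased Symbols

In this section $\epsilon$ is the reciprocal of an integer that is at least $30$.

## 4.1 Curves with Many Functions of Small Degree

**Theorem 4.** *Let $\ell$ be a prime power, $\nu\ge3$, and $Q=\ell^\nu$. There are function fields $F_1\subseteq F_2\subseteq\cdots$ over $\mathbb F_Q$, each with a set $\mathcal P$ of $N=N_k$ rational places and an effective divisor $H$ supported outside $\mathcal P$, such that:*

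1. *$N_k\le N_{k+1}\le Q^\nu N_k$ and $N_k\to\infty$;*
2. *$\deg H\le4\nu\ell N/Q$;*
3. *$\mathcal L(H)$ contains a nonconstant function, and $\dim\mathcal L(H)\ge N/Q^\nu$;*
4. *the genus satisfies $g-1\le N/\ell+\deg H$.*

*For fixed $\ell$ and $\nu$, these data can be computed deterministically in time polynomial in $N$.*

*Proof:* See Appendix A. □

**Remark 5.** The Drinfeld–Vlăduţ bound [9, Ch. 7] forces the genus of any such family to be at least about $N/\sqrt Q$. So the Riemann–Roch theorem yields no functions of degree near $N/Q$. Below we raise functions to powers as large as $Q/\ell^2$ and need the result to have degree much smaller than $N$. This is why Theorem 4 is needed. Large Riemann–Roch spaces of degree below the genus were considered, for another purpose, in [13].

## 4.2 A Basis in General Position

Let $Q=q^d$ with $d\ge2$. We write vectors of $\mathbb F_Q^m$ in an $\mathbb F_q$-basis $\psi_1,\dots,\psi_{md}$. For $T\subseteq[md]$, $\beta\in\mathbb F_Q^T$, and $0\le i<d$, define
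$$\omega_i(\beta)\triangleq\sum_{e\in T}\beta_e^{\,q^i}\psi_e\in\mathbb F_Q^m .$$
We call $i$ a *level*.

**Lemma 6.** *Let $\kappa\triangleq\lceil2\sqrt{md}\,\rceil$. There is a basis such that, for every $T\subseteq[md]$ and every set $I$ of levels with $|T|\le m|I|$, at most $Q^\kappa$ vectors $\beta\in\mathbb F_Q^T$ satisfy $\omega_i(\beta)=0$ for all $i\in I$.*

*Proof:* These $\beta$ are the $\mathbb F_Q$-linear relations among the vectors $\hat\psi_e\triangleq(\psi_e^{\,q^{-i}})_{i\in I}\in\mathbb F_Q^{m|I|}$, $e\in T$. Choose the $\psi_e$ independently and uniformly.

Vectors $\psi$ that are independent over $\mathbb F_q$ have conjugate tuples $(\psi^{q^{-i}})_{0\le i<d}$ that are independent over $\mathbb F_Q$. Therefore, given a subspace of $\mathbb F_Q^{m|I|}$ of codimension at least $\kappa$, the $\psi$ for which $\hat\psi$ lies in it form an $\mathbb F_q$-space of codimension at least $\kappa$.

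Suppose that the space of relations has dimension at least $\kappa$. Then at least $\kappa$ of the $\hat\psi_e$ lie in the span of their predecessors, and all these spans have codimension at least $\kappa$. This has probability at most $2^{md}q^{-\kappa^2}$. The sum over all $T$ and $I$ is at most $2^{3md}q^{-4md}\le1/4$. The $\psi_e$ form a basis with probability greater than $1/4$. □

## 4.3 A Dimension Bound

Fix such a basis, a function field $F/\mathbb F_Q$, and a set $\mathcal P$ of $N$ rational places. Let $G$ be a divisor of degree $k\ge0$, and let $x$ be a nonconstant function with pole divisor $E$. Both $G$ and $E$ are supported outside $\mathcal P$. For each $P\in\mathcal P$ we are given a set $T_P\subseteq[md]$ of erased positions, and we put $w_P\triangleq\lceil|T_P|/m\rceil$.

**Definition 7.** Let $j\le J\le d$, $Z\subseteq\{j,\dots,J-1\}$, and $y\in\mathbb Z$. Then $\mathcal B(j,Z,y)$ is the additive group of tuples $(f_0,\dots,f_{j-1})$, with $f_i\in\mathcal L(G+q^iyE)^m$, such that for each $P\in\mathcal P$ some $\beta\in\mathbb F_Q^{T_P}$ satisfies
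$$\omega_i(\beta)=f_i(P)\quad(i<j),\qquad \omega_i(\beta)=0\quad(i\in Z).$$
We write $B(j,Z,y)\triangleq\log_Q|\mathcal B(j,Z,y)|$.

Using a function together with its Frobenius twists is in the spirit of Stöhr and Voloch [14], and our approach was also prompted by the hidden-derivative method of [12]. The convexity in the next proof is the classical base-point-free pencil trick.

**Theorem 8.** *Suppose that $\epsilon^{-2}\le J\le d$, that $q^J\deg E\le\epsilon N$, and that*
$$\sum_{P}w_P\le J(N-k-13\epsilon N).\tag{1}$$
*Then*
$$B(J,\emptyset,0)\le JN\bigl(\kappa+m\exp(-\epsilon^2J/2)\bigr).$$

*Proof:* Let $c(i)\triangleq|\{P:w_P\le i\}|$ for $i\in\mathbb Z$. We first establish three inequalities, and then apply them along a random path.

*Convexity.* The map $\mu\colon(f_i)\mapsto(x^{q^i}f_i)$ sends $\mathcal B(j,Z,y)$ into $\mathcal B(j,Z,y+1)$, since we may replace $\beta$ by $x(P)\beta$. Consider the homomorphism $(f,f')\mapsto f+\mu f'$ from $\mathcal B(j,Z,y)^2$ to $\mathcal B(j,Z,y+1)$. If $(f,f')$ is in its kernel, then $f'$ determines $f$, and comparing orders at the poles of $x$ gives $f'\in\mathcal B(j,Z,y-1)$. Hence
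$$2B(j,Z,y)\le B(j,Z,y-1)+B(j,Z,y+1).\tag{2}$$

*Removing the top level.* For $j\ge1$ put
$$\alpha\triangleq|Z|,\qquad\bar\alpha\triangleq|Z|+j-1,\qquad\xi\triangleq q^{j-1}y\deg E .$$
The divisor at the top level $j-1$ has degree $k+\xi$. We claim that
$$B(j,Z,y)\le B(j-1,Z\cup\{j-1\},y)+\kappa N\qquad\text{if }k+\xi<c(\alpha),\tag{3}$$
$$B(j,Z,y)\le B(j-1,Z,y)+\kappa N\qquad\text{if }k+\xi<c(\bar\alpha).\tag{4}$$

For (3), map a tuple to $f_{j-1}$. The kernel is $\mathcal B(j-1,Z\cup\{j-1\},y)$. The vector $f_{j-1}$ is determined by its values at the $c(\alpha)$ places with $|T_P|\le m|Z|$. By Lemma 6 with $I=Z$, each of these values has at most $Q^\kappa$ possibilities.

For (4), delete $f_{j-1}$. The image lies in $\mathcal B(j-1,Z,y)$. The kernel has size at most $Q^{\kappa N}$ by the same argument with $I=Z\cup\{0,\dots,j-2\}$.

A step (3) increases $\alpha$ by one and fixes $\bar\alpha$. A step (4) decreases $\bar\alpha$ by one and fixes $\alpha$. Both divide $\xi$ by $q$.

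*Thresholds.* Let $\bar c(i)$ be the average of $c(i')$ over $i-1/\epsilon<i'\le i$. Let $\sigma(i)$ be the largest multiple of $q^J\deg E$ that is at most $\bar c(i)-k-5\epsilon N$. Then
$$0\le\sigma(i+1)-\sigma(i)\le2\epsilon N,\qquad k+\sigma(i)+5\epsilon N\le c(i).\tag{5}$$
By (1), $\sum_{i=0}^{J-1}c(i)\ge JN-\sum_Pw_P\ge J(k+13\epsilon N)$. Replacing $c$ by $\bar c$ lowers this sum by at most $N/\epsilon\le\epsilon JN$. Thus
$$\sum_{i=0}^{J-1}\sigma(i)\ge6\epsilon JN.\tag{6}$$

*The random path.* Start at $(J,\emptyset,0)$, and repeat the following step as long as $\sigma(\alpha)\le-4\epsilon N$ and $\sigma(\bar\alpha)\ge4\epsilon N$. Choose a random $\zeta\in\{\sigma(\alpha),\sigma(\bar\alpha)\}$ with mean $\xi$, and change the integer $y$ so that $\xi$ becomes $\zeta$. Then apply (3) if $\zeta=\sigma(\alpha)$, and (4) otherwise. By (5), the hypothesis of the chosen inequality holds.

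The random choice requires $\sigma(\alpha)\le\xi\le\sigma(\bar\alpha)$. This is true before the first step, where $\xi=0$. It is preserved because, by (5),
$$\sigma(\alpha+1)\le\sigma(\alpha)/q\le0\le\sigma(\bar\alpha)/q\le\sigma(\bar\alpha-1).$$
A step requires $\alpha<\bar\alpha$, so there are fewer than $J$ steps. By (2), each step lowers the expected value of $B$ by at most $\kappa N$.

The path ends in one of two ways.

- *It ends with $\sigma(\alpha)>-4\epsilon N$.* This happens at the start or after a step (3), so $y\le0$. By (5), $c(\alpha)>k$. Hence (3) removes all remaining levels, and $B(j,Z,y)\le j\kappa N$.
- *It ends with $\sigma(\bar\alpha)<4\epsilon N$.* By (6), this can only happen after a step (4). All remaining divisors have degree less than $N$, so $B(j,Z,y)\le JmN$.

In the second case, the sum of all chosen values is
$$\sum\zeta=\sum_{i=0}^{J-1}\sigma(i)-\sum_{i=\alpha}^{\bar\alpha}\sigma(i)\ge2\epsilon JN .$$
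The first $\xi$ is zero, each later $\xi$ is the previous $\zeta$ divided by $q$, and the last $\zeta$ is positive. Therefore
$$\sum(\zeta-\xi)\ge(1-1/q)\sum\zeta\ge\epsilon JN.$$
The left-hand side is a martingale with at most $J$ increments, each lying conditionally in an interval of length at most $2N$. By the Azuma–Hoeffding inequality, the second case has probability at most $\exp(-\epsilon^2J/2)$. The theorem follows. □

## 4.4 Tiling a Space of Functions

We next fill up a large space of functions by almost independent multiples of a small one. This is a linear analogue of the tilings of Ornstein and Weiss [15].

**Lemma 9.** *Let $F/\mathbb F_Q$ have a rational place. Let $A^+$ and $W$ be Riemann–Roch spaces of $F$ of dimensions $h^+\ge1$ and $k_0\le N$, and let $\Delta\ge1$ satisfy $\Delta h^+\le k_0-\epsilon N$. Then one can find in polynomial time $\theta_1,\dots,\theta_\Delta\in W$ such that the kernel of*
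$$\Theta\colon(A^+)^\Delta\to F,\qquad\Theta(a)\triangleq\sum_{j}a_j\theta_j,$$
*has dimension at most $N/(\epsilon Q)$.*

*Proof:* Start with all $\theta_j=0$. We show how to increase the rank of $\Theta$ whenever the kernel is too large. In that case the projection $K\subseteq A^+$ of the kernel to some coordinate $j$ has dimension greater than $N/(\epsilon Q\Delta)\ge h^+/(\epsilon Q)$.

For a finite-dimensional space $U\subseteq F$, let $\operatorname{ord}U$ be the set of orders of its nonzero elements at the rational place. It has $\dim U$ elements. For each $o\in\operatorname{ord}K$, at least $\epsilon N$ values $o'\in\operatorname{ord}W$ satisfy $o+o'\notin\operatorname{ord}(\operatorname{im}\Theta)$. So some $o'$ works for $\gamma\ge\epsilon\dim K>h^+/Q$ values of $o$. Choose $\theta'\in W$ of order $o'$, and set $\Theta'(a)\triangleq a_j\theta'$. Then there are $\gamma$ vectors in $\ker\Theta$ whose images under $\Theta'$ are independent modulo $\operatorname{im}\Theta$.

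Let $\rho$ be the rank of $\Theta$. Restrict $\Theta+\lambda\Theta'$ to these $\gamma$ vectors and a complement of $\ker\Theta$. One of its minors of size $\rho+\gamma$ equals $\lambda^\gamma$ times a polynomial that is nonzero at $\lambda=0$. The degree of this minor is at most $\operatorname{rank}\Theta'\le h^+$. It vanishes to order at least $\gamma$ wherever $\Theta+\lambda\Theta'$ has rank at most $\rho$. As $Q\gamma>h^+$, some $\lambda\in\mathbb F_Q$ gives a larger rank. Replace $\theta_j$ by $\theta_j+\lambda\theta'$. At most $N$ such steps occur. □

## 4.5 An Expander Subcode

The last tool is a linear-algebraic form of the list recovery of expander codes due to Hemenway and Wootters [16]. We include a proof of the version that we need.

**Lemma 10.** *For $t\ge4/\epsilon$ there is a constant $s_0=s_0(Q,t,\epsilon)$ with the following property. For every $h$, one can construct in time polynomial in $h$ a subspace $\mathcal T\subseteq(\mathbb F_Q^t)^h$ of dimension at least $(1-4\epsilon)th$ such that, if a subspace $V\subseteq\mathcal T$ has a projection of dimension at most $\epsilon t/4$ in each of the $h$ blocks, then $\dim V\le s_0$.*

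*Proof:* Put $\delta_0\triangleq\epsilon/4$ and $\lambda\triangleq\delta_0^2/(8Q^t)$. Powers of the Margulis–Gabber–Galil graphs give, for a constant $D$ and every square $n_0$, an explicit $D$-regular bipartite multigraph on $n_0+n_0$ vertices with the following mixing property [17]. Vertex sets of densities $\mu$ and $\mu'$ on the two sides span at most a fraction $\mu\mu'+\lambda\sqrt{\mu\mu'}$ of the edges. For bounded $h$ the lemma is trivial, so we may choose $n_0$ with $(1-\epsilon)h\le Dn_0\le h$.

Impose $\lceil\epsilon tD\rceil$ random linear checks on $(\mathbb F_Q^t)^D$. The expected number of nonzero solutions with at most $\delta_0D$ nonzero blocks is at most $2^DQ^{-3\epsilon tD/4}\le1/4$. There are at most $Q^{\epsilon t^2D/2}$ $t$-tuples of words that have rank at most $\epsilon t/4$ in every block. Each linearly independent such tuple satisfies the checks with probability at most $Q^{-\epsilon t^2D}$. Hence there is a local code that contains no word of the first kind and no independent tuple of the second. We find it by exhaustive search.

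Place $Dn_0$ blocks on the edges and set the other blocks to zero. Let $\mathcal T$ consist of the words that lie in the local code at every vertex. Counting checks gives the stated dimension. If a nonzero word touches vertex sets of densities $\mu$ and $\mu'$, it is nonzero on at least a fraction $\delta_0\sqrt{\mu\mu'}$ of the edges. Mixing then gives $\sqrt{\mu\mu'}\ge\delta_0-\lambda$. So the word is nonzero on at least a fraction $\delta_0(\delta_0-\lambda)$ of the edges.

Let $V$ be as in the statement. For a vertex $v$, let $Y_v\subseteq V^*$ be spanned by the coordinate functionals of the edges at $v$. By the choice of the local code, $|Y_v|\le Q^t$. For $\chi\in V^*$, let $\mu_\chi$ and $\mu'_\chi$ be the densities of the left and right vertices $v$ with $\chi\in Y_v$. Then $\sum_\chi\mu_\chi\le Q^t$ and $\sum_\chi\mu'_\chi\le Q^t$. Call $\chi$ *heavy* if $\mu_\chi\ge\lambda$. At most $Q^t/\lambda$ functionals are heavy.

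Consider a word of $V$ that is annihilated by all heavy functionals. If it is nonzero on an edge, then some $\chi$ that is not heavy belongs to $Y_v$ at both ends of that edge. The fraction of such edges is at most
$$\sum_\chi\Bigl(\lambda\mu'_\chi+\lambda\frac{\mu_\chi+\mu'_\chi}{2}\Bigr)\le2\lambda Q^t<\delta_0(\delta_0-\lambda).$$
So the word is zero, and $\dim V\le Q^t/\lambda$. □

# 5 Codes that Achieve Capacity

## 5.1 The Main Theorem

**Theorem 11.** *Fix a prime power $q$, $0<\delta<1$, and $\eta>0$. There are a constant $s$ and a deterministic algorithm that, given $n$, outputs in time polynomial in $n$ a generator matrix of a linear code $\mathscr C\subseteq\mathbb F_q^n$ of rate at least $1-\delta-\eta$ that is $(\delta,q^s)$-erasure list-decodable.*

*Proof:* We may assume that $\eta<1-\delta$. We may also assume that $n$ is large, since for bounded $n$ the whole space will do. Let $\epsilon\le\eta/30$ be the reciprocal of an integer.

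**Step 1: Constants.** Put $\nu\triangleq2/\epsilon$. Choose an integer $z\ge2$ with $z^{4\nu^2/(z-1)}\le1/(1-\epsilon)$, and put $c_0\triangleq z^{-4\nu^2}$. For a power $\ell$ of $q$, write $Q=\ell^\nu=q^d$ and $J\triangleq(1-\epsilon)d$. Then $J$ is an integer and $q^J=Q/\ell^2$. Since $c_0$ does not depend on $\ell$, we can fix $\ell$ so large that
$$\ell\ge z^2,\qquad\frac{8\nu}{\sqrt\ell}\le\epsilon,\qquad J\ge\epsilon^{-2},\qquad\frac1{\epsilon Q}+J\exp(-\epsilon^2J/2)\le\frac{c_0\epsilon^2}{8}.\tag{7}$$
Then fix an integer $m_0\ge4/\epsilon$ such that
$$\frac{J\lceil2\sqrt{md}\,\rceil}{m}\le\frac{c_0\epsilon^2}8\qquad\text{for all }m\ge m_0.\tag{8}$$

Take the last field $F$ of Theorem 4 with $m_0dN\le n$, and put $m\triangleq\lfloor n/(dN)\rfloor$. Then $m_0\le m\le m_0Q^\nu$ and $(1-\epsilon)n\le mdN\le n$. Find the basis of Lemma 6 by exhaustive search. By Theorem 4 and (7),
$$2\sqrt\ell\,q^J\deg H\le\epsilon N,\qquad g-1\le\epsilon N.\tag{9}$$

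**Step 2: A scale of slow growth.** For $1\le u\le\sqrt\ell$, the dimension of $\mathcal L(uH)$ lies between $N\ell^{-\nu^2}$ and $N$. Within this range $u$ can be multiplied by $z$ at least $\frac14\log_z\ell$ times. So there is an integer $u'\le\sqrt\ell/z$ with
$$\dim\mathcal L(zu'H)\le z^{4\nu^2}\dim\mathcal L(u'H).$$
Along the sequence $u',2u',\dots,zu'$, some step from $u$ to $u+u'$ therefore multiplies the dimension by at most $1/(1-\epsilon)$. Define
$$A\triangleq\mathcal L(uH),\qquad A'\triangleq\mathcal L(u'H),\qquad A^+\triangleq\mathcal L((u+u')H),$$
with dimensions $h$, $h'$, and $h^+$. Then $A'A\subseteq A^+$, and
$$h\ge(1-\epsilon)h^+,\qquad h'\ge c_0h^+,\qquad N/Q^\nu\le h^+\le\epsilon N.\tag{10}$$

**Step 3: The code.** Let $G_0$ be a multiple of $H$ with
$$(1-\delta-19\epsilon)N\le\deg G_0\le(1-\delta-18\epsilon)N .$$
By (9), $W\triangleq\mathcal L(G_0)$ has dimension $k_0\ge(1-\delta-20\epsilon)N$. Apply Lemma 9 with $\Delta\triangleq\lfloor(k_0-\epsilon N)/h^+\rfloor$. Then $\Delta\le Q^\nu$ and
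$$\Delta h^+\ge(1-\delta-22\epsilon)N\ge\epsilon N.\tag{11}$$

Put $t\triangleq\Delta m$, which is bounded independently of $n$. Let $\Theta_m\colon(A^+)^t\to F^m$ apply $\Theta$ to each of $m$ groups of $\Delta$ coordinates. Choose $h$ places of $\mathcal P$ at which evaluation is a bijection $A\to\mathbb F_Q^h$. This identifies $A^t$ with $(\mathbb F_Q^t)^h$, so Lemma 10 gives a subspace $\mathcal T\subseteq A^t$.

A message $a\in\mathcal T$ is encoded as follows. Compute $f=\Theta_m(a)\in\mathcal L(G_0+uH)^m$. For each $P\in\mathcal P$, write $f(P)$ in the basis $\psi_1,\dots,\psi_{md}$. Then append $n-mdN$ zeros. This map is $\mathbb F_q$-linear, and $\mathscr C$ is its image. All steps take polynomial time.

**Step 4: The list size.** Fix a set of at most $\delta n$ positions, and let $T_P$ be its part in the block of $P$. Let $V\subseteq\mathcal T$ be the $\mathbb F_q$-space of messages whose codewords are supported in this set.

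We apply Theorem 8 with a nonconstant $x\in\mathcal L(H)$ and with
$$G\triangleq G_0+(u+q^Ju')H .$$
By (9), $q^J\deg E\le\epsilon N$ and $k=\deg G\le(1-\delta-17\epsilon)N$. Condition (1) holds because
$$\sum_Pw_P\le\frac{\delta n}m+N\le\frac{\delta JN}{(1-\epsilon)^2}+N\le(\delta+4\epsilon)JN .$$

Let $a\in V$, $f=\Theta_m(a)$, and $b\in A'$. For each $P$ we have $f(P)=\sum_{e\in T_P}v_e\psi_e$ with $v_e\in\mathbb F_q$. Since $v_e^q=v_e$, the choice $\beta_e=b(P)v_e$ gives $\omega_i(\beta)=b(P)^{q^i}f(P)$ for every $i$. Hence
$$\bigl(bf,\;b^qf,\;\dots,\;b^{q^{J-1}}f\bigr)\in\mathcal B(J,\emptyset,0).\tag{12}$$

Now suppose that $a^{(1)},\dots,a^{(\rho)}\in V$ have $\mathbb F_Q$-independent values at one of the $h$ chosen places. Then they are independent over $F$, so $U\triangleq\sum_jA'a^{(j)}\subseteq(A^+)^t$ has dimension $\rho h'$. By (12), every element of $\Theta_m(U)$ is the first component of a tuple in the group $\mathcal B(J,\emptyset,0)$. Lemma 9, Theorem 8, (7), and (8) now give
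$$\rho h'\le\frac{mN}{\epsilon Q}+JN\bigl(\kappa+m\exp(-\epsilon^2J/2)\bigr)\le\frac{c_0\epsilon^2}{4}\,mN .$$
By (10) and (11), $h'\ge c_0\epsilon N/\Delta$. Thus $\rho\le\epsilon t/4$.

Lemma 10 therefore applies to the $\mathbb F_Q$-span of $V$, and $\dim_{\mathbb F_q}V\le ds_0$. As $t$ takes only boundedly many values, this is at most a constant $s$.

**Step 5: The rate.** Step 4 with the empty set shows that the kernel of the encoding has dimension at most $s$. By Lemma 10, (10), and (11),
$$\dim\mathscr C\ge d(1-4\epsilon)\Delta mh-s\ge(1-\delta-27\epsilon)mdN-s\ge(1-\delta-28\epsilon)n-s .$$
For large $n$, this is at least $(1-\delta-\eta)n$. □

## 5.2 Consequences

Taking $\delta=1-R-\eta$, we obtain codes that meet Lemma 3 up to $\eta n+O(1)$.

**Corollary 12.** *For every $0<R<1$ and $0<\eta<1-R$, there are a constant $r_0$ and polynomial-time constructible binary linear codes of rate at least $R$ with*
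$$d_{\min;r}>(1-R-\eta)n\qquad\text{for all }r_0\le r\le|\mathscr C|.$$

On a BEC with erasure probability $\delta'<1-R-\eta$, these codes leave $r_0$ or more candidates with probability at most $\exp(-n\,\mathsf D(1-R-\eta\,\|\,\delta'))$, by the Chernoff bound. Here $\mathsf D$ is the binary relative entropy in nats. With constant lists they thus approach the sphere-packing exponent at every rate below capacity.

The choice $\delta=1-\tau$ settles the high-noise question of [3], [4] for every constant $\tau$, with the optimal leading coefficient.

**Corollary 13.** *For all fixed $\tau,\gamma\in(0,1)$, there are polynomial-time constructible binary linear codes of rate at least $(1-\gamma)\tau$ that are list-decodable from a fraction $1-\tau$ of erasures with a list size independent of the blocklength.*

# 6 Conclusion

Over every fixed finite field, explicit linear codes can be made nearly MDS with respect to the $r$-wise Hamming distance for a constant $r$. They therefore achieve the list-decoding capacity for erasures.

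The result is asymptotic and the constants are very large. The proof gives an $s$ that is doubly exponential in a power of $1/\eta$, whereas random linear codes have $s=O(1/\eta)$. It does not cover the regime in which $1-\delta$ decreases polynomially with $n$. It also relies on the fact that erasures impose linear constraints, so it does not resolve the corresponding problem for errors.

# A Proof of Theorem 4

The notation of this appendix is local to it. Let $p$ be the characteristic, let $e\triangleq\ell^{\nu-1}$, and let $z$ be an indeterminate. Consider the $\mathbb F_\ell$-linear polynomial
$$\varphi(X)\triangleq X+zX^{e}-X^{Q}.$$
This defines one of the families of Drinfeld modules behind the towers of [8], and Sections A.1 and A.2 reprove variants of facts from there. The new part is the lower bound on $\dim\mathcal L(H)$.

## A.1 The Tower

Let $\Lambda_k$ be the set of roots of the $k$th iterate $\varphi^k$. It is an $\mathbb F_\ell$-space of dimension $k\nu$. Put $E_k\triangleq\mathbb F_Q(z,\Lambda_k)$. The polynomial $\varphi^k$ has leading coefficient $\pm1$ and derivative $1$. So the Galois extension $E_k/\mathbb F_Q(z)$ is unramified at all finite places, and reduction at such a place is injective on $\Lambda_k$.

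Modulo $z$ we have $X^Q=X-\varphi(X)$. Hence the Frobenius automorphism at every place above $z=0$ acts on $\Lambda_k$ as $1-\varphi$. Its order is the least power of $p$ that is at least $k$. Let $F_k$ be its fixed field, and put $N_k\triangleq[F_k:\mathbb F_Q(z)]$. Then $F_1=E_1$ and $F_k\subseteq F_{k+1}$. The place $z=0$ splits completely in $F_k$. This gives the set $\mathcal P$ and shows that $\mathbb F_Q$ is the full constant field.

The space $\Lambda_{k+1}$ is spanned by $\Lambda_k$ and $\nu$ further elements. An automorphism that fixes $\Lambda_k$ moves each of these by an element of $\Lambda_1$. So $[E_{k+1}:E_k]\le Q^\nu$, and consequently $N_1\le Q^\nu$ and $N_{k+1}\le Q^\nu N_k$.

Let $v$ be a valuation with $v(z)=-1$. By the Newton polygon, $\varphi$ has $e-1$ *small* roots of valuation $1/(e-1)$ and $Q-e$ *large* roots of valuation $-1/(Q-e)$. If $-1<v(\lambda)<1/(e-1)$, then $\varphi(X)=\lambda$ has a root of valuation $(v(\lambda)+1)/e$, which lies in the same interval. Starting from a large root, we obtain an element of $\Lambda_k$ whose valuation has a denominator divisible by $e^k$. Thus $N_k\ge e^k/(pk)$, which completes Part 1.

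## A.2 The First Field

The small roots show that $e-1$ divides every ramification index of $F_1$ above $z=\infty$. So the pole divisor of $z$ is $(e-1)H_0$ for a divisor $H_0$ of $F_1$. We use the same symbol for its pullbacks, and set
$$H\triangleq2\nu H_0 .$$
In $F_k$ we have $\deg H=2\nu N_k/(e-1)$, which gives Part 2.

Next we bound the genus $g_1$ of $F_1$. The differential $dz$ has order $0$ at all finite places. At an infinite place, let $x$ be a large root. Then $z=x^{Q-e}-x^{1-e}$ and $dz=-x^{-e}dx$. The completion of $F_1$ is generated over $\mathbb F_Q((1/x))$ by the small roots.

These lie in a tamely ramified extension. Indeed, substituting $X=\pi X'$ with $\pi^{e-1}=1/z$ turns $\varphi(X)/\pi$ into a polynomial with the separable reduction $X'+X'^e$, and Hensel's lemma applies. If $\varrho$ is the ramification index over $\mathbb F_Q((1/x))$, it follows that
$$\operatorname{ord}(dz)=e\varrho-\varrho-1<e\varrho=\frac{|\operatorname{ord}z|}{\ell-1}.$$
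Summing over all places gives $2g_1-2\le N_1/(\ell-1)$, and hence
$$g_1-1\le N_1/\ell.\tag{13}$$

Finally, we factor $\varphi$. Let $x_1,\dots,x_\nu$ be a basis of $\Lambda_1$, and define recursively
$$\tau_j\triangleq1/(L_{j-1}\circ\dots\circ L_1)(x_j),\qquad L_j(X)\triangleq X-\tau_j^{\ell-1}X^\ell .$$
The polynomial $L_{j-1}\circ\dots\circ L_1$ equals $X\prod_\lambda(1-X/\lambda)$, where $\lambda$ runs over the nonzero elements of the span $U$ of $x_1,\dots,x_{j-1}$. In particular, $\varphi=L_\nu\circ\dots\circ L_1$.

Given any valuation $v$, we may replace $x_j$ by an element of $x_j+U$ of maximal valuation without changing $\tau_j$. Then $v(1-x_j/\lambda)\le0$ for all $\lambda$, so $v(\tau_j)\ge-v(x_j)$. Nonzero roots are units at finite places, and at infinite places their valuation is at most $1/(e-1)$ when $v(z)=-1$. Therefore
$$\tau_1,\dots,\tau_\nu\in\mathcal L(H_0).\tag{14}$$
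Note that $\tau_1=1/x_1$ is not constant.

## A.3 The Different of the Generic Family

We now replace the $\tau_j$ by independent variables. Let $S\triangleq\mathbb F_Q[t_1,\dots,t_\nu]$, with fraction field $K$, and let $Y\triangleq t_1\cdots t_\nu$. From here on, $L_j(X)\triangleq X-t_j^{\ell-1}X^\ell$, with indices read modulo $\nu$, and $\Phi\triangleq L_\nu\circ\dots\circ L_1$. Let $M$ be the splitting field of $\Phi^k$ over $K$, and let $\mathcal O$ be the integral closure of $S$ in $M$.

The next bound does not depend on $k$. For bounds of this kind for Drinfeld modules, see Taguchi [18].

**Lemma 14.** *If $w\in M$ satisfies $\operatorname{Tr}_{M/K}(w\mathcal O)\subseteq S$, then $Y^2w\in\mathcal O$.*

*Proof:* Integrality over $S$ can be checked at the primes of height one. So it suffices to show that the different divides $Y^2$ at each of them. We use three standard facts, which need no assumption on the residue field [19, Ch. III]. The different can be computed after completion. It is multiplicative in towers. If a separable extension is generated by a root $\lambda$ of a monic polynomial $f$ with integral coefficients, then the different divides $f'(\lambda)$.

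At primes that do not divide $Y$, the polynomial $\Phi^k$ has a unit leading coefficient and derivative $1$, so the different is trivial.

Now complete at $t_j$, with $v(t_j)=1$. For each $i\in[\nu]$ we choose a sequence
$$a_0=1/t_i,\qquad L_{i-c}(a_c)=a_{c-1}\quad(c\ge1).$$
If $h\equiv i\pmod\nu$, then $L_{h-1}\circ\dots\circ L_1$ maps $a_{h-1}$ to $1/t_h$, a nonzero root of $L_h$. These elements, for $1\le h\le k\nu$, form a basis of the roots of $\Phi^k$. It is therefore enough to add up the contributions to the different as the $a_c$ are adjoined one at a time. There are three cases.

- Suppose $i-c\equiv j$ and $v(a_{c-1})>-1$. Hensel's lemma gives a solution $a_c$ in the current field with $v(a_c)=v(a_{c-1})$. We choose it, and the contribution is $0$.
- Suppose $i-c\not\equiv j$ and $v(a_{c-1})\ge0$. Then $a_c$ is integral, and its equation has a unit leading coefficient and derivative $1$. The contribution is $0$.
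- Suppose $i-c\not\equiv j$ and $v(a_{c-1})<0$. Then $v(a_c)=v(a_{c-1})/\ell$, and $1/a_c$ is a root of $X^\ell-(X^{\ell-1}-t_{i-c}^{\ell-1})/a_{c-1}$. The derivative is $X^{\ell-2}/a_{c-1}$, so the contribution is at most $(2-2/\ell)\,|v(a_{c-1})|$.

For $i\ne j$, only the first two cases occur. For $i=j$, the first step falls under the third case, and afterwards $v(a_c)>-1$, so the cases are exhaustive. The total contribution is at most $(2-2/\ell)(1+\ell^{-1}+\ell^{-2}+\cdots)=2$. □

## A.4 Functions of Small Degree

We lower degrees by extracting $p$-power roots. This device is modeled on the Frobenius proofs of global generation for adjoint bundles [20], [21].

Let $K_0\triangleq\mathbb F_Q(t_2/t_1,\dots,t_\nu/t_1)$. The polynomial $t_1\Phi(X/t_1)$ has its coefficients in $K_0$. Hence $M=M_0(t_1)$ for a finite separable extension $M_0/K_0$. We call the elements of $M_0t_1^D$ *homogeneous of degree $D$*. The reciprocal of a nonzero root of $\Phi^k$ is homogeneous of degree $1$. It lies in $\mathcal O$, because the linear coefficient of $\Phi^k$ is $1$.

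Let $w$ be a product of $D$ such reciprocals, and let $\mathsf P>D$ be a power of $p$. By separability, the monomials in $t_2/t_1,\dots,t_\nu/t_1$ with exponents less than $\mathsf P$ form a basis of $M_0$ over its subfield of $\mathsf P$th powers. So we can write
$$w=\sum_\alpha t^\alpha w_\alpha^{\mathsf P}.\tag{15}$$
Here $\alpha\in\{0,\dots,\mathsf P-1\}^\nu$ runs over the exponents with $|\alpha|\equiv D\pmod{\mathsf P}$, and $w_\alpha$ is homogeneous of degree $(D-|\alpha|)/\mathsf P\le0$.

For every $w'\in\mathcal O$,
$$\sum_\alpha t^\alpha\operatorname{Tr}(w_\alpha w')^{\mathsf P}=\operatorname{Tr}\bigl(w\,w'^{\mathsf P}\bigr)\in S .$$
The monomials with exponents less than $\mathsf P$ form a basis of $S$ over its $\mathsf P$th powers, and likewise for $K$. Hence $\operatorname{Tr}(w_\alpha w')\in S$. By Lemma 14, $Y^2w_\alpha$ lies in $\mathcal O$, and it is homogeneous of degree at most $2\nu$. The $i$th coefficient of its characteristic polynomial is therefore zero or a form in $t_1,\dots,t_\nu$ of degree at most $2\nu i$.

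We now specialize to the curve. Adjoining to a normal domain a root of a monic polynomial with unit derivative gives a normal domain. So $\mathcal O[1/Y]$ is generated over $S[1/Y]$ by the roots of $\Phi^k$. The substitution $t_j\mapsto\tau_j$ therefore extends to a homomorphism
$$\iota\colon\mathcal O[1/Y]\to E_k$$
that maps these roots bijectively onto $\Lambda_k$. By (14), the $i$th coefficient of the specialized characteristic polynomial lies in $\mathcal L(iH)$. Thus the poles of $\iota(Y^2w_\alpha)$ are bounded by $H$.

Choose finitely many products $w$ whose images span $E_k$ over $F_1$, and use one $\mathsf P$ for all of them. Let $U$ be the $F_1$-span of the resulting functions $\iota(Y^2w_\alpha)$. By (15), the $\mathsf P$th powers of a basis of $U$ span $E_k$ over $F_1$. Comparing dimensions gives $U=E_k$.

The trace from $E_k$ to $F_k$ is surjective and $F_1$-linear, and it preserves the bound on poles. So the space $\mathcal L(H)$ of $F_k$ contains a basis of $F_k$ over $F_1$. Its dimension is at least $N_k/N_1\ge N_k/Q^\nu$, which proves Part 3.

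Let $G$ be a divisor of $F_1$ of large degree. Multiplying the space $\mathcal L(G)$ of $F_1$ by this basis gives $(N_k/N_1)(\deg G+1-g_1)$ independent functions in the space $\mathcal L(G+H)$ of $F_k$. By the Riemann–Roch theorem, the latter space has dimension $(N_k/N_1)\deg G+\deg H+1-g$. Hence
$$g-1\le(N_k/N_1)(g_1-1)+\deg H,$$
and Part 4 follows from (13).

## A.5 Computability

We have $k=O(\log N_k)$ and $[E_k:\mathbb F_Q(z)]\le pkN_k$. The field $E_k$ is built by adjoining $k\nu$ roots of polynomials of degree $Q$.

All these roots are integral over $\mathbb F_Q[z]$, and their poles are bounded by those of $z$. At each stage, some linear combination of them with polynomial coefficients of degree $O(\log N_k)$ is a primitive element, and it can be found one coefficient at a time. Its minimal polynomial, and the expressions of the roots in terms of it, have size polynomial in $N_k$.

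Each stage needs only linear algebra and the factorization of polynomials in boundedly many variables over a fixed finite field, which takes deterministic polynomial time [22]. Linear algebra then gives the fixed field $F_k$ and a plane model for it. Finally, $\mathcal P$ and $H$ are read off from the zeros and poles of $z$, as in Section 2.2. □
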